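\documentclass[12pt,oneside]{article}

\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newenvironment{ack}
{\begin{trivlist}\item \textsc{Acknowledgments}~}{\end{trivlist}}
\newenvironment{proof}
{\begin{trivlist}\item \textsc{Proof:}~}{\hfill $\Box$\end{trivlist}}

\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\bd}{bd}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\ma}{\mathfrak{m}}
\newcommand{\bk}{\boldsymbol{k}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Every o-minimal field is the residue field\\ of a polynomially bounded one}
\author{Claude}
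\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every o-minimal field, with exactly its definable sets, is the residue field of a polynomially bounded o-minimal field. Over the reals the method gives two more results. Continuous functions on cubes generate an o-minimal structure if and only if they are uniform limits of polynomials obeying B\'ezout bounds that are independent of the degree. And every o-minimal expansion of the real field in a countable language is a reduct of an o-minimal structure generated by entire functions.
\end{abstract}

\section{Introduction}

By an o-minimal field we mean an o-minimal expansion of a real closed field, and definability allows parameters. If $V$ is a proper convex subring of an o-minimal field $R$, with maximal ideal $\ma$, we write $\st\colon V\to V/\ma$ for the residue map and $\st X$ for the image of $X\cap V^n$. The residue field, equipped with the relations $\st X$ for definable $X$, is denoted by $(V/\ma)_{\ind}$.

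\smallskip\noindent
We fix some notation. In whichever field is at hand, $I=[-1,1]$, and $d(x,Y)$ is the euclidean distance from $x$ to $Y$, with $d(x,\emptyset)=\infty$. The closure, frontier and boundary of $X$ are $\cl X$, $\fr X=\cl X\setminus X$ and $\bd X$. A \emph{component} is a definably connected component. The map $\theta(x)=x/\sqrt{1+x^2}$ is applied to tuples coordinatewise. For a $C^r$-function $u$ of $n$ variables, $\|u\|_r$ is the maximum of $|\partial^\alpha u|$ on $[-2,2]^n$ over all $|\alpha|\le r$. An element is \emph{infinitesimal over $R$} if its absolute value is below $R^{>0}$. Basic facts on o-minimality are taken from \cite{book}.

\smallskip\noindent
Our starting point is Ma\v{r}\'{\i}kov\'a's criterion.

\begin{theorem}[\cite{M1,M2}]
The structure $(V/\ma)_{\ind}$ is o-minimal if and only if, for every definable $f\colon R\to I$, the value $\st f(\epsilon)$ is the same for all sufficiently large $\epsilon\in\ma$.
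\end{theorem}

This says when the residue field is o-minimal. It does not say which structures arise, or what they inherit from $R$. If $V$ is $T$-convex, then the residue field is a model of the theory $T$ of $R$ \cite{DL}, so it is polynomially bounded whenever $R$ is. We show that under the condition above, polynomially bounded fields already produce everything.

\begin{theorem}\label{A}
For every o-minimal field $\bk$ there are an o-minimal field $K$ and a proper convex subring $V$ of $K$ with residue field $\bk$ such that:
\begin{enumerate}
\item the sets $\st X$, with $X\subseteq K^n$ definable in $K$, are exactly the closed subsets of $\bk^n$ definable in $\bk$; so $(V/\ma)_{\ind}$ and $\bk$ have the same definable sets;
\item for every definable $f\colon K\to K$ that is not ultimately zero there are $q\in\QQ$ and $a\in K^\times$ with $f(x)/x^q\to a$ as $x\to+\infty$;
\item $K$ is a model complete expansion of a real closed field by constants and by $C^\infty$-functions on unit cubes.
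\end{enumerate}
\end{theorem}

For instance, $\bk$ may be the real exponential field, or the transexponential structure of \cite{CKP}. There is no conflict with \cite{DL}, as $V$ does not contain all the constants of $K$.

Over $\RR$ the construction can be carried out with polynomials, and this characterizes o-minimality. Let $f=(f_i)$ be a finite or infinite sequence of continuous functions $f_i\colon I^{n_i}\to\RR$. (Every o-minimal expansion of the real field is generated by continuous functions on cubes: take the distance functions of the closed definable subsets of the cubes.) Let $p^\nu=(p^\nu_i)$, for $\nu\in\NN$, be tuples of real polynomials of the same arities. We write $p^\nu\to f$ if $p_i^\nu\to f_i$ uniformly on $I^{n_i}$ for each $i$.

Call $(p^\nu)$ \emph{uniformly o-minimal} if for each formula $\phi(x,y)$, with $y$ a single variable, there is $B$ such that in all the expansions of the real field by $(p_i^\nu|_{I^{n_i}})_i$, all the sets $\phi(a,\RR)$ have at most $B$ components. The \emph{B\'ezout number} $b_d(p)$ is the largest number of isolated points of a set
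$$\Bigl\{x\in I^N:\ Q\Bigl(x,\bigl(\partial^\alpha p_i(x_{\sigma(1)},\dots,x_{\sigma(n_i)})\bigr)_{i,\alpha,\sigma}\Bigr)=0\Bigr\}.$$
Here $1\le N\le d$, $Q$ is a real polynomial of degree at most $d$, the indices satisfy $i,|\alpha|\le d$, and $\sigma$ ranges over maps into $\{1,\dots,N\}$.

\begin{theorem}\label{B}
The following conditions on $f$ are equivalent:
\begin{enumerate}
\item $(\RR,+,\cdot,f)$ is o-minimal;
\item there is a uniformly o-minimal sequence of polynomial tuples $p^\nu\to f$;
\item there are polynomial tuples $p^\nu\to f$ with $\sup_\nu b_d(p^\nu)<\infty$ for every $d$.
\end{enumerate}
\end{theorem}

In our last result the approximating functions are themselves definable in an o-minimal structure on $\RR$. By an \emph{entire function} on $\RR^n$ we mean a real valued function that extends holomorphically to $\mathbb{C}^n$.

\begin{theorem}\label{C}
Let $f_i,\epsilon_i\colon\RR^{n_i}\to\RR$ be countably many continuous functions definable in one o-minimal expansion of the real field, with $\epsilon_i>0$. Then there are entire functions $h_i$ with $|h_i-f_i|<\epsilon_i$ on $\RR^{n_i}$ such that $(\RR,+,\cdot,(h_i)_i)$ is o-minimal.
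\end{theorem}

\begin{corollary}\label{D}
Every o-minimal expansion of the real field in a countable language is a reduct of an o-minimal structure generated by entire functions. If the language is finite, then one entire function suffices.
\end{corollary}

Applied to the examples of \cite{LGR} and \cite{RSW}, this gives an o-minimal structure generated by one entire function that has no $C^\infty$-cell decomposition, and another that defines a nowhere analytic function.

We use three known theorems.

\begin{theorem}[\cite{Es}; for $r=0$ see also \cite{Th}]\label{approx}
Let $R$ be an o-minimal field and $r<r'$. Let $f\colon R^n\to R$ be definable and $C^r$, and let $\epsilon\colon R^n\to R^{>0}$ be definable and continuous. Then there is a definable $C^{r'}$-function $g$ with $|\partial^\alpha(g-f)|<\epsilon$ on $R^n$ for all $|\alpha|\le r$.
\end{theorem}

\begin{theorem}[\cite{MS}]\label{ms}
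Let $\bk\preceq R$ be o-minimal fields, and suppose that $\bk$ is \emph{tame} in $R$: each element of the convex hull of $\bk$ differs from an element of $\bk$ by an infinitesimal over $\bk$. Then $X\cap\bk^n$ is definable in $\bk$ for every $X\subseteq R^n$ definable in $R$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.9]{Wi}}]\label{wilkie}
An expansion of the real ordered field by total $C^\infty$-functions is o-minimal if, for each quantifier-free formula $\phi(x,y)$, the number of connected components of $\phi(a,\RR^n)$ is bounded independently of $a$.
\end{theorem}

Corollary \ref{D} shows that Theorem \ref{wilkie} reaches, up to reducts, every o-minimal expansion of the real field in a countable language.

The closest earlier work is by Grigoriev \cite{Gr}. Using the divided differences of \cite{GY}, he showed that a residual set of restricted smooth functions on $\RR^n$ generate model complete o-minimal structures; see also Le Gal \cite{LG}. Section \ref{sec:count} proves a version of his theorem that holds over any o-minimal field, for functions of finite smoothness, and shows that the theory depends only on the sizes of certain finite sets. That uniformity lets us place generic functions next to an \emph{arbitrary} o-minimal structure without losing its bounds. In Theorem \ref{B}, the implication $2\Rightarrow1$ is an observation from \cite{HPP}, and $3\Rightarrow1$ is close to the theorems of the complement in \cite{Wi,FS}; the main point is $1\Rightarrow2$. Approximation by definable $C^\infty$-functions was known for exponential structures that have $C^\infty$-cell decomposition \cite{Fi}. For the structure induced on an o-minimal residue field by the pair $(R,V)$, see \cite{EM}.

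\smallskip\noindent
We leave one question open. Does Corollary \ref{D} hold for uncountable languages?

\section{Interpolation jets of definable functions}

Fix an index set $\Lambda$ and arities $n_i\ge1$ for $i\in\Lambda$. A \emph{tuple of order $r$} over an o-minimal field $R$ is a family $h=(h_i)_{i\in\Lambda}$ of definable $C^r$-functions $R^{n_i}\to R$. A \emph{value} of $h$ at $x\in R^N$ is an expression $\partial^\alpha h_i(x_{\sigma(1)},\dots,x_{\sigma(n_i)})$.

\begin{definition}
A \emph{jet} $J$ is given by $N,m\ge1$ and a finite nonempty $\Lambda_0\subseteq\Lambda$. Put $r(J)=2+mN\max_{i\in\Lambda_0}n_i$. Let $\cP$ be the space of tuples $(p_i)_{i\in\Lambda_0}$, where $p_i$ is a polynomial in $n_i$ variables of degree $<mN$ in each. For $h$ of order $r(J)$ and $x\in R^N$, let $P_xh\in\cP$ be obtained by Hermite interpolation of each $h_i$, in each variable, at the list $x_1,\dots,x_N$ with every entry repeated $m$ times. We set
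$$J_h\colon R^N\to R^N\times\cP,\qquad J_h(x)=(x,P_xh).$$
\end{definition}

Thus $P_xh$ is the element of $\cP$ that shares with $h$ the values $\partial^\alpha h_i(x_{\sigma(1)},\dots,x_{\sigma(n_i)})$ in which $i\in\Lambda_0$ and each $\alpha_s$ is less than the multiplicity of $x_{\sigma(s)}$ in the list. We call these the \emph{interpolation data} at $x$. When $J$ is fixed, $\|h\|_r$ means $\max_{i\in\Lambda_0}\|h_i\|_r$.

\begin{lemma}\label{jets}
Let $r=r(J)$.
\begin{trivlist}
\item[a)] $P_xh$ is linear in $h$, and $P_xp=p$ for $p\in\cP$. The map $x\mapsto P_xh$ is $C^1$. On $[-2,2]^N$, its entries and their first derivatives are bounded by $C\|h\|_r$, where $C\in\NN$ depends only on $J$.
\item[b)] The entries of $J_h(x)$ and $DJ_h(x)$ are semialgebraic functions, defined over $\QQ$ and independent of $h$, of $x$ and finitely many values of $h$ at $x$.
\item[c)] Any finitely many values of $h$ at $x$ are polynomials over $\QQ$ in the entries of $J_h(x)$, once $m$ and $\Lambda_0$ are large enough.
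\end{trivlist}
\end{lemma}
\begin{proof}
By Newton's formula, the coefficients of $P_xh$ are polynomials in $x$ and in divided differences $h_i[a^1;\dots;a^{n_i}]$, linear in the latter. Here $a^s$ is a list of $e_s+1\le mN$ coordinates of $x$, used as nodes for the $s$-th variable. A divided difference is a linear combination of values of $h_i$, with coefficients semialgebraic in the nodes. By Rolle's theorem, applied to one variable at a time, it equals $\partial^eh_i(\xi)/e!$ for some $\xi$ in the box spanned by the nodes. For all nodes $b,b'$, repeated or not, we have
$$h_i[\dots,b,\dots]-h_i[\dots,b',\dots]=(b-b')\,h_i[\dots,b,b',\dots].$$
So a divided difference is locally Lipschitz in its nodes if $h_i$ is $C^{|e|+1}$. If $h_i$ is $C^{|e|+2}$, then it is $C^1$, and its derivative with respect to a node is obtained by doubling that node. This gives a) and b). For c), take the same values of $P_xh$.
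\end{proof}

Let $S\subseteq I^N\times\cP$ be a definable $C^1$-submanifold of $R^N\times\cP$. A \emph{stratification for $S$} is a finite partition $\cS$ of $I^N\times\cP$ into definable $C^1$-submanifolds that satisfies Whitney's condition (a), and such that $S$ and $\fr S$ are unions of strata. If $S$ is semialgebraic over a real closed subfield, then it has a stratification that is semialgebraic over the same subfield \cite[\S9.7]{BCR}. If $R$ is an expansion of $\RR$, then every $S$ has one \cite[4.8]{DM}.

We call $h$ \emph{$\cS$-generic} if $J_h$ is transverse to all strata. In that case $J_h$ is transverse to $S$, and it misses the strata of dimension $<\dim\cP$. In the next two lemmas, $J$, $S$ and $\cS$ are fixed, $r=r(J)$, and $h$ is a tuple of order $r$ over $R$.

\begin{lemma}\label{generic}
For all $p\in\cP$ outside a set with empty interior, definable over the parameters of $h$, $S$ and $\cS$, the tuple $h+p$ is $\cS$-generic and
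$$\cl\bigl(J_{h+p}^{-1}(S)\bigr)=J_{h+p}^{-1}(\cl S).$$
\end{lemma}
\begin{proof}
The image of $J_{h+p}$ is the fiber over $p$ of the submersion $\Theta(x,q)=q-P_xh$. So $J_{h+p}$ is transverse to a stratum exactly when $p$ is a regular value of $\Theta$ on that stratum, and the definable Sard theorem applies.

Next let $W=\{(p,x):J_{h+p}(x)\in S\}$. As $(p,x)\mapsto J_{h+p}(x)$ is a homeomorphism, $(\cl W)_p=J_{h+p}^{-1}(\cl S)$. Trivialize the pair $(\cP\times R^N,W)$ over the pieces of a definable partition of $\cP$ \cite[Chapter 9]{book}. Over the interiors of the pieces we have $(\cl W)_p=\cl(W_p)$.
\end{proof}

\begin{lemma}\label{persist}
Let $h$ be $\cS$-generic, let $U\subseteq R^N$ be definable and open, and let $C\subseteq R^N$ be definable and closed. There is $\delta\in R^{>0}$ such that for every $R'\succeq R$ and every tuple $h'$ of order $r$ over $R'$ with $\|h'-h\|_r<\delta$:
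\begin{trivlist}
\item[a)] $h'$ is $\cS$-generic;
\item[b)] if $\dim S=\dim\cP$, then $J_{h'}^{-1}(S)$ is finite, and has as many points as $J_h^{-1}(S)$;
\item[c)] if $U$ meets $J_h^{-1}(S)$, then it meets $J_{h'}^{-1}(S)$;
\item[d)] if $C$ misses $J_h^{-1}(\cl S)$, then it misses $J_{h'}^{-1}(\cl S)$.
\end{trivlist}
If $R$ and $R'$ have underlying set $\RR$, then a) and the finiteness in b) hold even for $C^r$-functions $h'$ that are not definable.
\end{lemma}
\begin{proof}
a) Let $T_y$ be the tangent space at $y$ of the stratum through $y$. By condition (a), the set of pairs $(y,v)$ with $v$ a unit vector orthogonal to $T_y$ is closed. Hence so is the set $A$ of pairs $(y,\ell)$, with $\ell\colon R^N\to R^N\times\cP$ linear, such that $\operatorname{im}\ell+T_y\ne R^N\times\cP$. The image of $I^N$ under $(J_h,DJ_h)$ is closed, bounded and disjoint from $A$. So its distance from $A$ is at least some element of $R^{>0}$, also in $R'$. Now use Lemma \ref{jets} a). Part d) follows in the same way, from the distance between $J_h(C\cap I^N)$ and $\cl S$.

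b) An $\cS$-generic $J_{h'}$ misses $\fr S$. So $J_{h'}^{-1}(S)$ is closed, bounded and discrete, hence finite. All $h_t=h+t(h'-h)$ with $0\le t\le1$ are $\cS$-generic. Thus $\{(t,x):0\le t\le 1,\ J_{h_t}(x)\in S\}$ is closed and bounded, and by the implicit function theorem it is locally the graph of a continuous function of $t$. The size of its fiber over $t$ is therefore locally constant, and so constant.

c) Let $x^0\in U\cap J_h^{-1}(S)$, and let $e$ be the codimension of $S$. The case $e=0$ is clear. Otherwise, near $J_h(x^0)$, write $S$ as the zero set of a definable $C^1$-submersion $\psi$ into $R^e$. Choose a small closed ball $Q\subseteq U\cap[-2,2]^N$ around $x^0$ in an $e$-dimensional affine subspace, such that $\Phi=\psi\circ J_h|_Q$ has invertible derivative everywhere and vanishes only at $x^0$. The maps $\psi$ and $D\psi$ are uniformly continuous on a closed bounded neighborhood of $J_h(Q)$. So for small $\delta\in R^{>0}$, the map $\Phi'=\psi\circ J_{h'}|_Q$ is defined, has invertible derivative, and has smaller norm at $x^0$ than anywhere on the boundary sphere of $Q$. Then $|\Phi'|$ attains its minimum at an interior point, and this point is a zero of $\Phi'$.
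\end{proof}

\section{The theory of a count}\label{sec:count}

Fix a real closed field $F$. A \emph{sample} is a pair $(R,h)$, where $R\supseteq F$ is an o-minimal field and $h$ is a tuple of some order over $R$. Let $L$ be the language of ordered rings with constants for $F$ and function symbols $h_{i,\alpha}$. In a sample we interpret $h_{i,\alpha}$ as $\partial^\alpha h_i$ on $I^{n_i}$ and as $0$ elsewhere. (If the order is less than $|\alpha|$, any interpretation will do.)

\begin{definition}
A \emph{test} is a pair $\tau=(J,S)$, where $J$ is a jet and $S\subseteq I^N\times\cP$ is a $C^1$-cell, semialgebraic over $F$. Put $d(\tau)=\dim S-\dim\cP$ and $M_\tau=J_h^{-1}(S)$. A \emph{count} $c$ assigns a natural number to each test with $d(\tau)=0$.

A sample \emph{passes} $\tau$ if it has order $r(J)$, the map $J_h$ is transverse to $S$, and, in case $d(\tau)=0$, the set $M_\tau$ has exactly $c(\tau)$ points. A statement holds in \emph{almost all} samples if there are finitely many tests such that it holds in every sample that passes them. Let $T_c$ be the set of $L$-sentences true in almost all samples. The count is \emph{realizable} if every finite set of tests is passed by some sample.
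\end{definition}

In a sample that passes $\tau$, the set $M_\tau$ is empty or a $C^1$-submanifold of dimension $d(\tau)$. It is empty if $d(\tau)<0$. For each $r$, almost all samples have order $r$.

\begin{theorem}\label{Tc}
If $c$ is realizable, then $T_c$ is complete, model complete and o-minimal, and its prime model has property 2 of Theorem \ref{A}.
\end{theorem}

Here is the plan of the proof. Each sample is o-minimal, so we may use all of o-minimal geometry in it; the task is to make bounds and formulas independent of the sample. We cut the sets $M_\tau$ down to lower dimension without losing any component of a fiber, until we reach finite sets, whose sizes are prescribed by $c$. This gives uniform finiteness. The frontier of $M_\tau$ lies in sets of the same kind and of lower dimension, and this gives complements.

A \emph{basic set} is given by a condition on $x\in I^N$ that is semialgebraic over $F$ in $x$ and finitely many values of $h$ at $x$. A \emph{projection set} is the image of a basic set under a coordinate projection. We regard both as formulas, to be interpreted in samples. \emph{Until the end of Lemma \ref{complement}, all assertions about them are meant to hold in almost all samples, and all tests, formulas, ranks and bounds that we produce are independent of the sample.}

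By Lemma \ref{jets}, the basic sets are the sets $J_h^{-1}(S)$ with $S\subseteq I^N\times\cP$ semialgebraic over $F$. So each is a finite union of sets $M_\tau$. We say that it has \emph{dimension $\le d$} if this can be arranged with all $d(\tau)\le d$. Projection sets are closed under finite unions, finite intersections, and images and preimages under coordinate projections between cubes.

\begin{lemma}\label{rank}
Let $\tau=(J,S)$ be a test with $d(\tau)=d$. Let finitely many maps $\psi\circ J_h$ on $M_\tau$ be given, each $\psi$ being semialgebraic over $F$. Then $M_\tau$ is the union of a basic set of dimension $<d$ and finitely many sets $M_{\tau'}$ with $d(\tau')=d$. Each $M_{\tau'}$ is open in $M_\tau$, and the given maps are $C^1$ of constant rank on it.
\end{lemma}
\begin{proof}
Partition $S$ into $C^1$-cells on which the maps $\psi$ are $C^1$. The cells of lower dimension contribute a basic set of dimension $<d$, and the others are open in $S$. So we may assume that the $\psi$ are $C^1$ on $S$. The tangent space of $M_\tau$ at $x$ is the preimage under $DJ_h(x)$ of the tangent space of $S$ at $J_h(x)$. Hence the ranks of our maps at $x$ are semialgebraic functions of $J_h(x)$ and $DJ_h(x)$. By Lemma \ref{jets} b), they partition $M_\tau$ into basic sets. Write each of these as a union of sets $M_{\tau'}$, which are submanifolds of $M_\tau$. Those with $d(\tau')>d$ are empty, and those with $d(\tau')=d$ are open in $M_\tau$.
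\end{proof}

\begin{lemma}\label{cut}
Let $d(\tau)=d$, and let $\pi$ be a coordinate projection whose restriction to $M_\tau$ has rank $<d$ everywhere. Then some basic set $Z\subseteq M_\tau$ of dimension $<d$ meets every component of every fiber of $\pi|_{M_\tau}$.
\end{lemma}
\begin{proof}
For $y=(x,p)\in R^N\times\cP$ put $\rho(y)=\min\{1,d(y,\fr S)\}/(1+|x|^2)$. This function is continuous, and positive on $S$ because cells are locally closed. Let $w_0=\rho\circ J_h$ and $w_s=x_s$ for $1\le s\le N$. Define $u_0=\pi$ and $u_{s+1}=(u_s,w_s)$. Let $Z$ be the lower dimensional set that Lemma \ref{rank} provides for $u_0,\dots,u_{N+1}$.

Let $C$ be a component of a fiber. The sets $\{x\in C:w_0(x)\ge\eta\}$ with $\eta>0$ are closed and bounded. So we can maximize $w_0$ on $C$, then $w_1$ among the maxima of $w_0$, and so on. This yields a point $a\in C$.

Suppose that $a\notin Z$. Then all $u_s$ are $C^1$ of constant rank near $a$ in $M_\tau$. The rank of $u_0$ is $<d$ and that of $u_{N+1}$ is $d$, so some $u_{s+1}$ has larger rank than $u_s$. Near $a$, the fiber of $u_s$ through $a$ is a manifold on which $w_s$ has nonzero differential. A small connected piece of it lies in $C$. On this piece $w_0,\dots,w_{s-1}$ are constant, while $w_s$ takes values above $w_s(a)$. This contradicts the choice of $a$.
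\end{proof}

\begin{lemma}\label{finite}
Let $Z$ be a basic set and $\pi$ a coordinate projection.
\begin{trivlist}
\item[a)] $\pi(Z)$ is a finite union of sets $\pi(M_\tau)$ with $\pi|_{M_\tau}$ an immersion.
\item[b)] There is $B\in\NN$ such that every fiber of $\pi|_Z$ has at most $B$ components.
\end{trivlist}
\end{lemma}
\begin{proof}
Let $Z$ have dimension $\le d$. We use induction on $d$, for all $\pi$ at once. For $d\le0$, part a) is trivial and the count gives b). Let $d>0$. Both statements pass to finite unions. So by Lemma \ref{rank} and induction we may assume that $Z=M_\tau$ with $d(\tau)=d$, and that all coordinate projections have constant rank on $Z$.

If $\pi$ has rank $<d$, then Lemma \ref{cut} gives a basic set of dimension $<d$ with the same image, and whose fibers have at least as many components. So induction applies.

If $\pi$ has rank $d$, then a) holds. For b), choose $d$ of the coordinates of $\pi$ that form a map $(\pi',w)$ of rank $d$ on $Z$, where $w$ is a single coordinate. The fibers of $\pi'|_Z$ are one-dimensional manifolds on which $w$ has no critical points. By Rolle's theorem, $w$ is injective on each of their components. So a fiber of $\pi|_Z$ has no more points than the fiber of $\pi'|_Z$ containing it has components. Since $\pi'$ has rank $d-1$, the previous case bounds this number.
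\end{proof}

\begin{lemma}\label{boundary}
For $n\ge1$, the boundary of a projection set $X\subseteq I^n$ is contained in a projection set $Y$ with $\dim Y<n$.
\end{lemma}
\begin{proof}
By Lemma \ref{finite} a), we may assume that $X=\pi(M_\tau)$, where $\pi|_{M_\tau}$ is an immersion and $d(\tau)\le n$. As $M_\tau$ is bounded,
$$\cl X=\pi(\cl M_\tau)\subseteq X\cup X',\qquad\text{where }X'=\pi\bigl(J_h^{-1}(\fr S)\bigr).$$
The basic set $J_h^{-1}(\fr S)$ has dimension $<d(\tau)$. If $d(\tau)<n$, take $Y=X\cup X'$. If $d(\tau)=n$, then $X$ is open, and we take $Y=X'$.
\end{proof}

\begin{lemma}\label{complement}
If $X\subseteq I^n$ is a projection set, then so is $I^n\setminus X$.
\end{lemma}
\begin{proof}
We use induction on $n$. For $n=0$, Lemma \ref{finite} a) writes $X$ as a union of images of sets $M_\tau$ with $d(\tau)\le0$. So the count decides whether $X$ is empty.

Let $n\ge1$. Suppose that $W\subseteq I^m$ is a projection set, with $1\le m\le n$. By Lemma \ref{finite} b), there is a bound $B$ on the number of components of the fibers $W_a\subseteq I$, for $a\in I^{m-1}$. The sets $\{a:|W_a|\ge e\}$ are projection sets. Hence so is
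$$W^\infty=\{a:W_a\text{ is infinite}\}=\{a:|W_a|\ge B+1\},$$
and by induction so are the sets $W^e=\{a:|W_a|=e\}$ for $e\le B$. For $1\le s\le e$, the graph of the function $y_s$ that sends $a\in W^e$ to the $s$-th point of $W_a$ is also a projection set.

\smallskip\noindent
{\bf Claim.} If $m<n$ and $W\subseteq I^m$ is a projection set with $\dim W<m$, then $W$ is a finite union of projection sets, on each of which the omission of some coordinate is injective.

For $m=0$ the set $W$ is empty. For $m>0$ it is the union of the graphs of the $y_s$ and of $W\cap(W^\infty\times I)$. On the graphs we omit the last coordinate. For the rest, note that $\dim W^\infty<m-1$, and apply the claim for $m-1$ to $W^\infty$.

\smallskip\noindent
Now take $Y\supseteq\bd X$ from Lemma \ref{boundary}, and enlarge it to contain $I^{n-1}\times\{-1,1\}$. For $a\in Y^e$, the points $y_s(a)$ and the intervals between them partition $I$. Each of these pieces is contained in $X_a$ or disjoint from it. Which case occurs is determined by whether the point, or the midpoint of the interval, belongs to $X_a$. These conditions on $a$ define projection sets in $I^{n-1}$, and by induction so do their negations. Hence $(Y^e\times I)\setminus X$ is a projection set.

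By the claim, $Y^\infty$ is a finite union of projection sets $A$ such that some coordinate projection $\lambda\colon I^n\to I^{n-1}$ is injective on $A\times I$. For these,
$$(A\times I)\setminus X=(A\times I)\cap\lambda^{-1}\bigl(I^{n-1}\setminus\lambda(X\cap(A\times I))\bigr),$$
which is a projection set by induction.
\end{proof}

\noindent\textsc{Proof of Theorem \ref{Tc}:}
The theory $T_c$ is consistent because $c$ is realizable. Consider the formulas defining sets $X$ for which $\theta(X)$ is a projection set, modulo $T_c$. They include the semialgebraic conditions over $F$ and the graphs of the $h_{i,\alpha}$. By Lemma \ref{complement} they are closed under Boolean operations and quantification, so they include all $L$-formulas. Thus every formula is equivalent to an existential one. The case $n=0$ of Lemma \ref{complement} gives completeness, and Lemma \ref{finite} b) gives o-minimality. It also follows that every $0$-definable subset of $I^n$ is a projection set.

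Let $K$ be the prime model. All its elements are $0$-definable. After replacing $x$ by $1/x$, and $f$ by $1/f$ if necessary, it suffices to consider a definable $f\colon(0,b)\to I\setminus\{0\}$, with $0<b<1$, and to show that $f(x)/x^q$ has a nonzero limit at $0$ for some $q\in\QQ$. By Lemma \ref{finite} a), the graph of $f$ is a finite union of projections of sets $M_\tau$ with $d(\tau)\le1$.

Let $H=K\langle\epsilon\rangle$, with $\epsilon>0$ infinitesimal over $K$, and let $v$ be the valuation of $H$ whose ring is the convex hull of $K$. Its residue field is $K$. For one of our tests $\tau=(J,S)$ there is $z\in M_\tau(H)$ having $\epsilon$ and $f(\epsilon)$ among its coordinates. Let $E$ be the field generated over $F$ by the entries of $J_h(z)$. Then
$$\operatorname{trdeg}_FE\le\dim S\le\dim\cP+1.$$
The map $J_h$ is $0$-definable and continuous on $I^N$. So the residue of $J_h(z)$ is $J_h(\bar z)$, where $\bar z\in I^N(K)$ is the residue of $z$. Since $J_h$ misses every subset of $I^N\times\cP$ that is semialgebraic over $F$ and has dimension $<\dim\cP$, the point $J_h(\bar z)$ has transcendence degree at least $\dim\cP$ over $F$. As $v$ is trivial on $F$, Abhyankar's inequality shows that $v(E^\times)$ has rational rank at most $1$. Hence $v(f(\epsilon))=qv(\epsilon)$ for some $q\in\QQ$, and the residue of $f(\epsilon)/\epsilon^q$ is the required limit.\hfill$\Box$

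\section{The residue field}\label{sec:res}

Let $\bk$ be an o-minimal field, and let $f=(f_i)_{i\in\Lambda}$ be a tuple of order $0$ over $\bk$. We alternate between smoothing $f$ and making it generic, each time at a scale that is infinitesimal over everything done before.

\smallskip\noindent
{\em Construction of $c$:\/}
We define $\bk=R_0\preceq R_1\preceq\cdots$ and tuples $g^j$ of order $j$ over $R_j$, starting with $g^0=f$. Given $R_j$ and $g^j$, let $R_j'=R_j\langle\epsilon_j\rangle$, with $\epsilon_j>0$ infinitesimal over $R_j$. By Theorem \ref{approx} there are $C^{j+1}$-functions $\tilde g_i$, definable in $R_j'$, with $\|\tilde g_i-g_i^j\|_j<\epsilon_j$. Well-order the pairs $(i,\beta)$ with $i\in\Lambda$ and $\beta\in\{0,\dots,j\}^{n_i}$. Adjoin to $R_j'$ elements $t_{i,\beta}>0$ in this order, each infinitesimal over the model generated so far. Let $R_{j+1}$ be the resulting model, and put
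$$g_i^{j+1}(y)=\tilde g_i(y)+\sum_\beta t_{i,\beta}\,y^\beta.$$
The $t_{i,\beta}$ are independent over $R_j'$ in the sense of definable closure. Every model is tame in its extension by one infinitesimal, so by transfinite induction $\bk$ is tame in each $R_j$. We have $\|g_i^{j+1}-g_i^j\|_j<2\epsilon_j$, and hence
\begin{equation}\label{close}
\|g_i^l-g_i^j\|_j<3\epsilon_j\qquad\text{for all }l>j.
\end{equation}

Let $F=\bigcup_jR_j$. This is an elementary extension of $\bk$, and the pairs $(F,g^l)$ are samples. Let $\tau=(J,S)$ be a test over $F$, with a semialgebraic stratification $\cS$. Call $j$ \emph{good for $\tau$} if $j\ge r(J)$ and both $S$ and $\cS$ are defined over $R_{j-1}$. All large $j$ are good.

For good $j$ we can write $g^j=g'+p$, where the coefficients of $p\in\cP$ are independent over the parameters of $g'$, $S$ and $\cS$. So $g^j$ satisfies both conclusions of Lemma \ref{generic}. By (\ref{close}), for $l>j$ the distance $\|g^l-g^j\|_{r(J)}$ is less than \emph{every} $\delta\in R_j^{>0}$. So Lemma \ref{persist} applies to $h=g^j$ and $h'=g^l$, for all $U$ and $C$ definable in $R_j$. In particular, if $d(\tau)=0$, then $M_\tau$ has the same finite size for all $g^l$ with $l\ge j$. We let $c(\tau)$ be this size.

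\smallskip\noindent
Each test is now passed by $(F,g^l)$ for all large $l$. So $c$ is realizable. Since $T_c$ is complete, it consists of the sentences true in $(F,g^l)$ for all large $l$. Let $K\supseteq F$ be its prime model, and let $V$ be the convex hull of $\bk$ in $K$. This is a proper convex subring, as $1/\epsilon_0\notin V$.

For $X$ definable in $K$, or in some $R_j$ with $j\ge1$, let $\st X$ be the set of $a\in\bk^n$ that differ from a point of $X$ by an infinitesimal over $\bk$. These fields contain nonzero infinitesimals, so
\begin{equation}\label{stformula}
\st X=\{a\in\bk^n:\ d(a,X)<s\text{ for all }s\in\bk^{>0}\}.
\end{equation}

\begin{lemma}\label{stlemma}
Let $X\subseteq I^n$ be a projection set, and let $X_j$ be its interpretation in $(R_j,g^j)$. Then $\st X(K)=\st X_j$ for all large $j$.
\end{lemma}
\begin{proof}
We may assume that $X=\pi(M_\tau)$. Let $j$ be good for $\tau$, and let $a\in\bk^n$ and $s\in\bk^{>0}$.

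Suppose that $d(a,X_j)<s$. Apply Lemma \ref{persist} c) to $U=\{x:|\pi(x)-a|<s\}$. It shows that $d(a,X)<s$ holds in $(F,g^l)$ for all $l>j$. So it holds in $K$.

Suppose that $d(a,X_j)>s$. Then $C=\{x:|\pi(x)-a|\le s\}$ misses $\cl(J_{g^j}^{-1}(S))=J_{g^j}^{-1}(\cl S)$. By Lemma \ref{persist} d), we have $d(a,X)\ge s$ in $(F,g^l)$ for all $l>j$, and so in $K$. Now use (\ref{stformula}).
\end{proof}

\noindent\textsc{Proof of Theorem \ref{A}:}
Let $\Lambda$ be the set of all nonempty closed definable $Y\subseteq I^n(\bk)$, for $n\ge1$, and let $f_Y=d(\cdot,Y)$. Construct $(K,V)$ as above. Properties 2 and 3 hold by Theorem \ref{Tc}; note that $T_c$ says that the $h_{i,\alpha}$ are the successive derivatives of $h_{i,0}$ on the cube.

Every definable $X\subseteq I^n(K)$ is $0$-definable, hence given by a projection set. If $X=\{b\}\subseteq I$, then $X_j$ is a singleton for large $j$, and $\st X_j\ne\emptyset$ by tameness. By Lemma \ref{stlemma}, $b$ is infinitely close to an element of $\bk$. After scaling, the same holds for every $b\in V$. Thus the residue field of $V$ is $\bk$, and our $\st$ is the residue map.

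For general definable $X\subseteq I^n(K)$ we have $\st X=\st X_j$ for large $j$. The set $\{(a,s)\in\bk^{n+1}:d(a,X_j)<s\}$ is definable in $\bk$ by Theorem \ref{ms}. So by (\ref{stformula}), $\st X$ is definable in $\bk$ and closed.

Conversely, let $Y\in\Lambda$, and put $X=\{x\in I^n:h_{Y,0}(x)\le3\epsilon_0\}$. By (\ref{close}), for $j\ge1$,
$$Y(R_j)\subseteq X_j\subseteq\{x:d(x,Y(R_j))<6\epsilon_0\}.$$
Hence $\st X(K)=Y$.

Finally, $\theta(\st X)=\st(\theta(X))\cap(-1,1)^n$ for every $X\subseteq K^n$. So $\st X$ is closed and definable for every definable $X$. If $Y\subseteq\bk^n$ is closed and definable, choose $X'\subseteq I^n(K)$ with $\st X'=\cl\theta(Y)$. Then $Y=\st\theta^{-1}(X'\cap(-1,1)^n)$. As every definable set of $\bk$ is a Boolean combination of closed ones, property 1 follows.\hfill$\Box$

\smallskip\noindent
The same conclusion holds for residue fields that are not o-minimal.

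\begin{corollary}
If $W$ is a proper convex subring of an o-minimal field $R$, then its residue field, with the induced structure, is also the residue field of a convex subring of a polynomially bounded o-minimal field.
\end{corollary}
\begin{proof}
Apply Theorem \ref{A} to $\bk=R$, and take the preimage of $W$ in $V$. Its residue map is the composition of the two residue maps. Now use property 1, and the fact that a definable set of $R$ and its closure have the same image in the residue field of $W$.
\end{proof}

\section{Limits of polynomials}

In this section $\Lambda$ is countable, and tests and counts are taken over the field of real algebraic numbers. Enumerate the tests as $\tau_1,\tau_2,\dots$, with semialgebraic stratifications $\cS_1,\cS_2,\dots$ over this field.

\begin{lemma}\label{unif}
Let $c$ be a count, and let $p^\nu$ be tuples of real polynomials such that each test is passed by $p^\nu$ for all large $\nu$. Then $(p^\nu)$ is uniformly o-minimal.
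\end{lemma}
\begin{proof}
By Theorem \ref{Tc}, for each $\phi(x,y)$ some sentence of $T_c$ bounds the number of components of all sets defined by $\phi(a,y)$. This sentence holds for all large $\nu$. Each of the finitely many other structures is semialgebraic, and has a bound of its own.
\end{proof}

\noindent\textsc{Proof of Theorem \ref{B}:}
$1\Rightarrow2$. Extend $f_i$ to $\RR^{n_i}$ by composing with the nearest point retraction onto the cube. Carry out the construction of Section \ref{sec:res} for $\bk=(\RR,+,\cdot,f)$, and restrict its count to our tests. Fix $\nu\ge1$. For large $j$, the tuple $g^j$ is $C^j$, it is $\cS_m$-generic and passes $\tau_m$ for all $m\le\nu$, and $|g_i^j-f_i|<1/\nu$ on $I^{n_i}$ for $i\le\nu$. This is a first-order property of the parameters of finitely many $g_i^j$. Since $\bk\preceq R_j$, some real functions $g_i$ definable in $\bk$ have the same property.

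By the Weierstrass theorem there are polynomials $p_i^\nu$ with $\|p_i^\nu-g_i\|_j$ as small as we like. By Lemma \ref{persist} we can choose them so that $p^\nu$ passes $\tau_1,\dots,\tau_\nu$, and $|p_i^\nu-f_i|<2/\nu$ on $I^{n_i}$ for $i\le\nu$. Put $p_i^\nu=0$ for the indices not involved. Then $p^\nu\to f$, and Lemma \ref{unif} applies.

\smallskip\noindent
$2\Rightarrow1$. A nonprincipal ultraproduct of the structures $(\RR,+,\cdot,(p_i^\nu|_{I^{n_i}})_i)$ is o-minimal. The convex hull of $\QQ$ in it has residue field $\RR$. The induced structure on $\RR$ is weakly o-minimal by \cite{BP}, and hence o-minimal \cite{HPP}. It defines the graph of $f_i$, which is the standard part of the graph of the $i$-th function of the ultraproduct on its cube.

\smallskip\noindent
$2\Rightarrow3$. The derivatives of $p_i^\nu$ on the cube are uniformly definable from $p_i^\nu|_{I^{n_i}}$. So the sets of isolated points counted by $b_d$ form finitely many definable families of finite sets, defined by the same formulas for all $\nu$. Uniform o-minimality bounds the size of their projections to the coordinate axes, and hence their size.

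\smallskip\noindent
$3\Rightarrow2$. For each $\nu\ge1$ we define $q^{\nu,0}=p^\nu,q^{\nu,1},q^{\nu,2},\dots$. By Lemma \ref{generic}, we obtain an $\cS_m$-generic tuple $q^{\nu,m}$ by adding to $q^{\nu,m-1}$ a small element of the space $\cP$ of $\tau_m$. Let $\delta_m$ be given by Lemma \ref{persist} for $q^{\nu,m}$. We take the $m$-th summand smaller than $2^{-m}\min\{1/\nu,\delta_1,\dots,\delta_{m-1}\}$ in $\|\cdot\|_r$, where $r$ is at least the orders of the jets of $\tau_1,\dots,\tau_m$. Put $q^\nu=q^{\nu,\nu}$. Then $q^\nu\to f$. For $m\le\nu$ the tuple $q^\nu$ is $\cS_m$-generic, and if $d(\tau_m)=0$, then $M_{\tau_m}$ has the same size for $q^\nu$ as for $q^{\nu,m}$.

We bound this size independently of $\nu$. The degree of $q^{\nu,m}-p^\nu$ is bounded in terms of $m$. So for $q^{\nu,m}$, the set $M_{\tau_m}$ is a union of sets
$$\{x\in I^N:\ Q=0,\ Q_1>0,\dots,Q_s>0\},$$
where $Q$ and the $Q_t$ are polynomials in $x$ and values of $p^\nu$. The number of these sets, the degrees, and the values that occur depend only on $m$. Each of the sets is finite and open in $\{x\in I^N:Q=0\}$, so it consists of isolated points of the latter. Condition 3 now gives the bound.

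By a diagonal argument we pass to a subsequence along which each of these sizes is eventually constant. The eventual values form a count, and Lemma \ref{unif} applies to the subsequence of $(q^\nu)$.\hfill$\Box$

\section{Entire functions}

In this section $\Lambda$ is countable, and ``definable'' refers to the o-minimal expansion of the real field given in Theorem \ref{C}. A \emph{global test} is a pair $\tau=(J,S)$, where $S\subseteq\RR^N\times\cP$ is a $C^1$-cell, semialgebraic over the real algebraic numbers. There are countably many. A tuple $h$ of $C^{r(J)}$-functions, definable or not, \emph{passes} $\tau$ if $J_h$ is transverse to $S$ and, in case $\dim S=\dim\cP$, the set $J_h^{-1}(S)$ is finite. Lemma \ref{jets} holds for such $h$ as well.

\begin{lemma}\label{global}
If a tuple $h$ of $C^\infty$-functions passes all global tests, then $(\RR,+,\cdot,h)$ is o-minimal.
\end{lemma}
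\begin{proof}
Read Lemmas \ref{rank}, \ref{cut} and \ref{finite} for the single tuple $h$, with $\RR^N$ in place of $I^N$, global tests in place of tests, and ordinary connected components. The proofs are unchanged. Besides semialgebraic cell decomposition, they use only the rank theorem, Rolle's theorem, and maxima on closed bounded sets. The factor $1/(1+|x|^2)$ in Lemma \ref{cut} supplies the boundedness, and the finiteness of $J_h^{-1}(S)$ replaces the count.

Given a quantifier-free formula $\phi(x,y)$, introduce new variables for its subterms. Then $\phi(a,\RR^n)$ is the projection of the fiber over $a$ of one basic set. So Lemma \ref{finite} b) gives the hypothesis of Theorem \ref{wilkie}.
\end{proof}

For a finite tuple $g$ of definable $C^r$-functions and a tuple $\delta$ of positive definable continuous functions, let $U(g,r,\delta)$ be the set of all $C^r$-tuples $h$ with
$$|\partial^\alpha(h_i-g_i)|\le\delta_i\ \text{ on }\RR^{n_i},\quad\text{for all }i\text{ and all }|\alpha|\le r.$$
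Write $\Delta_\varrho$ for the closed ball of radius $\varrho$ around $0$ in any of the spaces $\mathbb{C}^{n}$.

The domain is no longer compact, so Lemma \ref{persist} does not apply directly. The idea of the next proof is to absorb $g$ and its behavior at infinity into the set $S$. The new set is definable rather than semialgebraic, but it lies over a cube.

\begin{lemma}\label{weighted}
Let $\tau=(J,S)$ be a global test whose indices occur in $g$, let $r\ge r(J)$, and let $L,\varrho,\eta>0$. There are a definable $e\in U(0,r,\delta)$ and a tuple $\delta'$ such that every element of $U(g+e,r,\delta')$ passes $\tau$. Moreover, $e_i$ agrees on $\{|x|\le L\}$ with a polynomial of absolute value $<\eta$ on $\Delta_\varrho$.
\end{lemma}
\begin{proof}
We may assume that the indices of $g$ are those of $J$.

\smallskip\noindent
{\bf Claim 1.} There is a positive definable $C^r$-function $w_i$ on $\RR^{n_i}$, constant on $\{|x|\le L\}$, whose derivatives of order $\le r$ are bounded by a constant multiple of $\delta_i$.

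Put $\varphi(t)=t^{-r-1}\min\{\delta_i(x):|x|^2\le t\}$. It tends to $0$ as $t\to\infty$, and by o-minimality so do its derivatives. So for large $|x|$, the derivatives of order $\le r$ of $\varphi(|x|^2)^{r+1}$ are $O(|x|^r\varphi(|x|^2))$, which is $O(\delta_i(x))$. Glue this function to a positive constant by a semialgebraic $C^r$-cutoff.

\smallskip\noindent
Let $\omega\colon\RR\to(-1,1)$ be a semialgebraic $C^r$-diffeomorphism that is linear on $[-L,L]$. Its derivatives of order $\le r$ are bounded. We apply it coordinatewise. For a $C^r$-tuple $u$, put $\hat u_i=w_i\cdot(u_i\circ\omega)$. Let $A_x\colon\cP\to\cP$ be the linear map $p\mapsto P_x\hat p$.

\smallskip\noindent
{\bf Claim 2.} $A_x$ is invertible, and $P_x\hat u=A_x(P_{\omega(x)}u)$.

The coordinates of $x$ and of $\omega(x)$ have the same multiplicities, and $w_i$ and $\omega'$ have no zeros. So by the product and chain rules, the interpolation data of $\hat u$ at $x$ vanish if and only if those of $u$ at $\omega(x)$ do. Apply this to $p\in\cP$ for the first assertion, and to $u-P_{\omega(x)}u$ for the second.

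\smallskip\noindent
By Claim 2 and Lemma \ref{jets}, the formula $\Psi(\omega(x),p)=(x,P_xg+A_xp)$ defines a definable $C^1$-diffeomorphism $(-1,1)^N\times\cP\to\RR^N\times\cP$, and
$$J_{g+\hat u}=\Psi\circ J_u\circ\omega.$$
Put $S'=\Psi^{-1}(S)\subseteq I^N\times\cP$, and take a definable stratification $\cS$ for $S'$. Lemma \ref{generic}, for the zero tuple, gives arbitrarily small $\cS$-generic $p\in\cP$. For small $p$, the tuple $e=\hat p$ lies in $U(0,r,\delta)$ by Claim 1, and satisfies the last assertion of the lemma. By Lemma \ref{persist} and the displayed identity, there is $\eta_0>0$ such that $g+\hat u$ passes $\tau$ for every $C^r$-tuple $u$ with $\|u-p\|_r<\eta_0$.

Given $h\in U(g+e,r,\delta')$, define $v_i=((h_i-g_i-e_i)/w_i)\circ\omega^{-1}$ on $(-1,1)^{n_i}$. The derivatives of $v_i$ of order $\le r$ at $\omega(x)$ are bounded by $C_i(x)\delta_i'(x)$, where $C_i$ is a positive definable continuous function that does not depend on $h$. Choose $\delta_i'$ so that this bound is $\eta_0/2$ times the square of the distance from $\omega(x)$ to the boundary of the cube. Then $v_i$ extends by zero to a $C^r$-function on $\RR^{n_i}$, and $\|v\|_r<\eta_0$. Since $h=g+\hat u$ with $u=p+v$, the tuple $h$ passes $\tau$.
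\end{proof}

The next lemma is Whitney's approximation theorem \cite{Wh}. We recall its proof because we need the second assertion.

\begin{lemma}\label{whitney}
Let $u\colon\RR^n\to\RR$ be $C^r$, let $\delta\colon\RR^n\to\RR^{>0}$ be continuous, and let $\varrho,\eta>0$. There is an entire function $b$ with $|\partial^\alpha(b-u)|<\delta$ on $\RR^n$ for all $|\alpha|\le r$. If $u$ vanishes on $\{|x|\le3\varrho+1\}$, then we can also arrange that $|b|<\eta$ on $\Delta_\varrho$.
\end{lemma}
\begin{proof}
Put $L=3\varrho+1$, $A_0=\{|x|\le L+1\}$, and $A_m=\{L+m\le|x|\le L+m+1\}$ for $m\ge1$. Take smooth compactly supported $\chi_m$ that equal $1$ near $A_m$ and, for $m\ge1$, vanish on $\{|x|\le L+m-1\}$. Fix small numbers $\eta_m>0$. Let $u_0=u$, let $b_m$ be the convolution of $\chi_mu_m$ with $(\lambda_m/\pi)^{n/2}e^{-\lambda_m|x|^2}$, and let $u_{m+1}=u_m-b_m$.

Each $b_m$ is entire, and for large $\lambda_m$ it is within $\eta_m$ of $\chi_mu_m$ in the $C^r$-norm on $\RR^n$. For real $t$ and complex $z$ with $|z|\le|t|/3$ we have $\operatorname{Re}\sum_s(z_s-t_s)^2\ge|t|^2/3$. So for large $\lambda_m$ we also get $|b_m|<\eta_m$ on $\Delta_{(L+m-1)/3}$, if $m\ge1$, and also if $m=0$ and $u$ vanishes on $\{|x|\le L\}$. Thus $b=\sum_mb_m$ is entire if $\sum_m\eta_m<\eta$, and it satisfies the second assertion.

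On $A_m$, the $C^r$-norm of $u_{m+1}$ is less than $\eta_m$. That of $b_{m+1}$ is less than $C_{m+1}\eta_m+\eta_{m+1}$, where $C_{m+1}$ depends only on $\chi_{m+1}$ and $r$. That of $b_l$ is less than $\eta_l$ for $l\ge m+2$. So $u-b$ has $C^r$-norm at most $(1+C_{m+1})\eta_m+\sum_{l>m}\eta_l$ on $A_m$. We can choose the $\eta_m$ in advance so that this is less than $\min_{A_m}\delta$ for all $m$.
\end{proof}

\noindent\textsc{Proof of Theorem \ref{C}:}
A \emph{stage} consists of a set $U(g,r,\delta)$, on finitely many indices, together with a tuple of entire functions $a\in U(g,r,\delta/2)$. A new index $i$ can be added to any stage. To do so, use Theorem \ref{approx} to find a definable $C^r$-function $g_i$ with $|g_i-f_i|<\epsilon_i/3$, put $\delta_i=\epsilon_i/3$, and take $a_i$ from Lemma \ref{whitney}. Then every $h\in U(g,r,\delta)$ satisfies $|h_i-f_i|<\epsilon_i$.

\smallskip\noindent
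{\bf Claim.} Let a stage $(g,r,\delta,a)$ contain the indices of a global test $\tau=(J,S)$, and let $\varrho,\eta>0$. Then there is a stage $(g',r',\delta',a')$ with $U(g',r',\delta')\subseteq U(g,r,\delta)$, such that all elements of $U(g',r',\delta')$ pass $\tau$, and $|a'-a|<\eta$ on $\Delta_\varrho$.

Put $r'=\max\{r+1,r(J)\}$. In each arity fix a semialgebraic $C^{r'}$-function with values in $[0,1]$, equal to $1$ on $\{|x|\le1\}$ and to $0$ on $\{|x|\ge2\}$. Let $\chi$ be its composition with $x\mapsto x/L$. The derivatives of $\chi$ of positive order $\le r'$ are $O(1/L)$. So we can fix $L\ge3\varrho+1$ with
$$\chi\cdot(a-g)\in U(0,r,6\delta/10).$$
Let $q$ consist of Taylor polynomials of $a$ of such high degree that $\chi\cdot(q-a)\in U(0,r,\delta/20)$ and $|q-a|<\eta/3$ on $\Delta_\varrho$. By Theorem \ref{approx}, take a definable $C^{r'}$-tuple $\tilde g$ with $(1-\chi)(\tilde g-g)\in U(0,r,\delta/20)$. Then
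$$g^*=\chi q+(1-\chi)\tilde g$$
is definable and $C^{r'}$, lies in $U(g,r,7\delta/10)$, and equals $q$ on $\{|x|\le L\}$.

Apply Lemma \ref{weighted} to $g^*$, $r'$, $\delta/10$ and $\eta/3$. This gives $e$ and $\delta'$, and we may assume that $\delta'\le\delta/5$. Put $g'=g^*+e$. Then $U(g',r',\delta')\subseteq U(g,r,\delta)$, and all its elements pass $\tau$. On $\{|x|\le L\}$, the tuple $g'$ agrees with polynomials $q'$ such that $|q'-a|<2\eta/3$ on $\Delta_\varrho$. Lemma \ref{whitney}, applied to $g'-q'$, gives entire functions $b$ with $|b|<\eta/3$ on $\Delta_\varrho$ and $a'=q'+b\in U(g',r',\delta'/2)$. This proves the claim.

\smallskip\noindent
Enumerate the global tests. At step $j$, add the $j$-th index and the indices of the $j$-th test, as far as they are new, and apply the claim to that test with $\varrho=j$ and $\eta=2^{-j}$. For each $i$, the successive functions $a_i$ converge locally uniformly on $\mathbb{C}^{n_i}$ to an entire function $h_i$. The sets $U(g,r,\delta)$ decrease and are closed under such limits, so $h$ belongs to all of them. Hence $|h_i-f_i|<\epsilon_i$ for all $i$, and $h$ passes every global test. Lemma \ref{global} completes the proof.\hfill$\Box$

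\smallskip\noindent
To deduce Corollary \ref{D}, note that the given structure is generated by countably many nonempty closed definable sets $Y_i$, and so by the functions $d(x,Y_i)$. Apply Theorem \ref{C} to $f_i(t,x)=d(x,Y_i)$ and $\epsilon_i(t,x)=1/(1+t^2)$. Then
$$d(x,Y_i)=\lim_{t\to\infty}h_i(t,x),$$
so $Y_i$ is definable from $h_i$. For a finite language, finitely many $Y_i$ suffice, and we may take them in a common $\RR^n$. Then use the single function $f(t,s,x)=\sum_is_i\,d(x,Y_i)$.

\begin{ack}
Several techniques above are borrowed. The use of interpolation to extend multijets across the diagonals is from \cite{GY,Gr}. Lemma \ref{persist} a) is the classical openness of transversality to (a)-regular stratifications, due to Feldman (see \cite{Tr}). Lemma \ref{cut} is a form of Gabrielov's fiber cutting \cite{Ga}, and Lemma \ref{finite} b) uses Khovanskii's Rolle argument \cite{Kh}. The passage from boundaries to complements follows the pattern of \cite{Ga,Wi}.
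\end{ack}

\begin{thebibliography}{99}

\bibitem{BP} Y. Baisalov and B. Poizat, Paires de structures o-minimales, J. Symbolic Logic 63 (1998).

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{CKP} A. Chernikov, E. Kaplan and A. Padgett, A transexponential o-minimal structure, arXiv:2612.33644.

\bibitem{book} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.

\bibitem{DL} L. van den Dries and A. Lewenberg, $T$-convexity and tame extensions, J. Symbolic Logic 60 (1995).

\bibitem{DM} L. van den Dries and C. Miller, Geometric categories and o-minimal structures, Duke Math. J. 84 (1996).

\bibitem{EM} C. Ealy and J. Ma\v{r}\'{\i}kov\'a, Model completeness of o-minimal fields with convex valuations, J. Symbolic Logic 80 (2015); corrections in arXiv:2006.08124.

\bibitem{Es} J. Escribano, Approximation theorems in o-minimal structures, Illinois J. Math. 46 (2002).

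\bibitem{Fi} A. Fischer, Smooth approximation of definable continuous functions, Proc. Amer. Math. Soc. 136 (2008).

\bibitem{FS} A. Fornasiero and T. Servi, Definably complete and Baire structures and Pfaffian closure, arXiv:0803.3560.

\bibitem{Ga} A. Gabrielov, Projections of semi-analytic sets, Funct. Anal. Appl. 2 (1968).

\bibitem{Gr} A. Grigoriev, On o-minimality of extensions of $\RR$ by restricted generic smooth functions, arXiv:math/0506109.

\bibitem{GY} A. Grigoriev and S. Yakovenko, Topology of generic multijet preimages and blow-up via Newton interpolation, J. Differential Equations 150 (1998).

\bibitem{HPP} E. Hrushovski, Y. Peterzil and A. Pillay, Groups, measures, and the NIP, J. Amer. Math. Soc. 21 (2008).

\bibitem{Kh} A. Khovanskii, \emph{Fewnomials}, American Mathematical Society, 1991.

\bibitem{LG} O. Le Gal, A generic condition implying o-minimality for restricted $C^\infty$-functions, Ann. Fac. Sci. Toulouse Math. 19 (2010).

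\bibitem{LGR} O. Le Gal and J.-P. Rolin, An o-minimal structure which does not admit $C^\infty$ cellular decomposition, Ann. Inst. Fourier 59 (2009).

\bibitem{M1} J. Ma\v{r}\'{\i}kov\'a, O-minimal fields with standard part map, Fund. Math. 209 (2010).

\bibitem{M2} J. Ma\v{r}\'{\i}kov\'a, O-minimal residue fields of o-minimal fields, Ann. Pure Appl. Logic 162 (2011).

\bibitem{MS} D. Marker and C. Steinhorn, Definable types in o-minimal theories, J. Symbolic Logic 59 (1994).

\bibitem{RSW} J.-P. Rolin, P. Speissegger and A. J. Wilkie, Quasianalytic Denjoy--Carleman classes and o-minimality, J. Amer. Math. Soc. 16 (2003).

\bibitem{Th} A. Thamrongthanyalak, Definable smoothing of continuous functions, Illinois J. Math. 57 (2013).

\bibitem{Tr} D. Trotman, Stability of transversality to a stratification implies Whitney (a)-regularity, Invent. Math. 50 (1979).

\bibitem{Wh} H. Whitney, Analytic extensions of differentiable functions defined in closed sets, Trans. Amer. Math. Soc. 36 (1934).

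\bibitem{Wi} A. J. Wilkie, A theorem of the complement and some new o-minimal structures, Selecta Math. (N.S.) 5 (1999).

\end{thebibliography}

\end{document}
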